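\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator{\tr}{tr}

\title{Oblivious Routing and Nearly Linear Work Approximation\\ for Generalized Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a generalized flow, each edge multiplies the flow that crosses it by a gain. We show that R\"acke's oblivious routing theorem survives arbitrary gains. For each $p\in[1,\infty]$, every $n\times m$ matrix with at most two nonzeros per column has a linear oblivious routing that is $(2+o(1))\ln n$-competitive in $\ell_p$. With three nonzeros per column the best ratio can be $\Omega(\sqrt{n/\log n})$. Our main tool extends the localization of electrical flows to all two-sparse matrices. We build the routings recursively from weighted least squares solves. This gives $(1+\epsilon)$-approximations for undirected generalized flows, and for two-sparse $\ell_1$ and $\ell_\infty$ regression, in $\tO(m/\epsilon^2)$ work and $\tO(1/\epsilon^2)$ depth. The best previous running time was $\tO(m+n^{3/2})$, with polynomial depth. The same method shows that the largest projection constant of a subspace of $\ell_\infty^m$ of branch-width $\tau$ is $\Theta(\sqrt\tau\log(m/\tau))$.
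\end{abstract}

\section{Introduction}
Generalized flows model networks in which goods leak, earn interest or are converted in transit. They also capture linear programs with two nonzeros per column. For ordinary undirected graphs, fast approximation algorithms rest on a structural fact: one linear map routes every demand almost optimally \citep{Rae08}. Such maps serve as preconditioners, and have led to algorithms with nearly linear work and polylogarithmic depth \citep{She13,KLOS14,Pen16,AKL24}. The usual constructions use cuts and trees. Once a cycle can create or destroy flow, cuts no longer certify optimality and a tree can no longer route every feasible demand. Algorithms for generalized flows have accordingly remained slower.

\subsection{Problem Definition}
Call $B\in\RR^{n\times m}$ \emph{two-sparse} if each column has at most two nonzero entries. We assume that $n,m\ge2$ and that $B$ has no zero row. An edge from $u$ to $v$ with gain $g$ and capacity $c$ is the column $c(g\mathbf e_v-\mathbf e_u)$. Flows may be negative, which means that the edge is used backwards with gain $1/g$. For a demand $b\in\range(B)$, let
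\[
\opt_p(b)=\min\{\|f\|_p: Bf=b\}.
\]
For $p=\infty$ this is the minimum congestion form of undirected generalized maximum flow. For $p=1$ it is generalized transshipment, where the column scalings encode costs.

A \emph{linear oblivious routing} is a matrix $R$ with $BRb=b$ for all $b\in\range(B)$. It is \emph{$\alpha$-competitive in $\ell_p$} if $\|Rb\|_p\le\alpha\opt_p(b)$ for all such $b$, or equivalently if $\|RB\|_p\le\alpha$. We study the following question.

\medskip\noindent
{\bf P:} \emph{Does every two-sparse matrix have a $\mathrm{polylog}(n)$-competitive oblivious routing, whatever its gains? Can undirected generalized flows be $(1+\epsilon)$-approximated with nearly linear work and polylogarithmic depth?}
\medskip

\citet{JKLS25} set the goal of closing the gap between ordinary and generalized flows. Problem {\bf P} is our formulation of the undirected, approximate part of that gap.

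\subsection{Our Results}
Both answers are yes. We write $|N|$ for the entrywise absolute value of a matrix or vector $N$.

\begin{theorem}\label{thm:routing}
For every two-sparse $B\in\RR^{n\times m}$ and every $p\in[1,\infty]$, there is a linear oblivious routing $R$ with
\[
\big\||RB|\big\|_p\le 2\big(1+\sqrt{\ln 2n}\big)^2 .
\]
In contrast, for infinitely many $n$ there is a matrix with $n$ rows and at most three nonzeros per column for which every linear oblivious routing has ratio $\Omega(\sqrt{n/\log n})$, in both $\ell_1$ and $\ell_\infty$.
\end{theorem}

The bound on $|RB|$ also covers many commodities at once: if $Bf_k=b_k$ for all $k$, then $\sum_k|Rb_k|\le|RB|\sum_k|f_k|$. In that setting and for $p=\infty$, the order $\log n$ is necessary already for grids \citep{MMVW97,BL99}.

We count arithmetic operations, and $\tO$ hides factors polylogarithmic in $m/(\epsilon\delta)$.

\begin{theorem}\label{thm:fast}
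Let $B\in\RR^{n\times m}$ be two-sparse, scaled so that its entries lie in $[-1,1]$. Let $p\in\{1,\infty\}$ and $\epsilon,\delta\in(0,1/2)$. Each of the following can be computed with high probability in $\tO(m/\epsilon^2)$ work and $\tO(1/\epsilon^2)$ depth.
\begin{enumerate}
\item[(a)] Given $b\in\range(B)$, a flow $f$ with $\|f\|_p\le(1+\epsilon)\opt_p(b)$ and $\|Bf-b\|_p\le\delta\opt_p(b)$.
\item[(b)] Given $y\in\RR^m$, a vector $x$ such that, for all $x^*\in\RR^n$,
\[
\|B^\top x-y\|_p\le(1+\epsilon)\big(\|B^\top x^*-y\|_p+\delta\|x^*\|_p\big)+\delta\|y\|_p .
\]
\end{enumerate}
\end{theorem}

The additive error $\delta$ costs only polylogarithmic factors, as in \citet{JKLS25}. Our algorithm uses very little about $B$, and it applies to a second class of matrices. Branch-width is defined in Section~\ref{sec:width}. It is at most the dimension, and at most the treewidth plus one.

\begin{theorem}\label{thm:width}
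Let $V\subseteq\RR^m$ have branch-width at most $\tau$, where $1\le\tau\le m$. For every $p\in[1,\infty]$ there is a projection onto $V$ of $\ell_p$ norm at most $\sqrt\tau\,\big(2+\log_{3/2}(m/\tau)\big)$. For $p\in\{1,\infty\}$:
\begin{enumerate}
\item[(a)] The bound is optimal up to a constant factor whenever $m$ and $\tau$ are powers of two with $2\le\tau\le m/2$.
\item[(b)] Given $\tau$ and $x_0$, the problem $\min_{y\in V}\|x_0-y\|_p$ can be $(1+\epsilon)$-approximated with high probability by $\tO(\tau^2/\epsilon^2)$ weighted least squares solves, made in $\tO(\tau/\epsilon^2)$ adaptive rounds.
\end{enumerate}
\end{theorem}

\paragraph{Directed capacities.} Suppose that $Bf=b$, $0\le f\le u$ is feasible. Substituting $f_e=u_e(1+x_e)/2$ in Theorem~\ref{thm:fast}(a) gives a flow that meets the demand to high accuracy and satisfies $-\epsilon u\le f\le(1+\epsilon)u$. We do not obtain exact nonnegativity or a logarithmic dependence on $1/\epsilon$, so the directed high-accuracy problem is not solved here.

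\subsection{Prior Work}
\citet{DS08} solved lossy flow problems to high accuracy in $\tO(m^{3/2})$ time by an interior point method. The best bound we know for generalized flows and two-sparse linear programs is $\tO(m+n^{3/2})$, due to \citet{JKLS25}. A recent algorithm for two-sparse convex sums takes $\tO(m+n\sqrt m)$ time \citep{TS26}. These algorithms solve harder problems than ours, but we know of no better bound for the undirected problem with constant $\epsilon$. They also perform a polynomial number of sequential iterations. So do general regression methods, which use about $d^{1/3}$ linear solves in dimension $d$ \citep{JLS22}. For constant $\epsilon$, Theorem~\ref{thm:fast} improves the running time on sparse instances by a factor of about $\sqrt n$, and makes the depth polylogarithmic.

For ordinary graphs, \citet{Rae08} proved the optimal $O(\log n)$ ratio for congestion, and \citet{ER09} treated $\ell_p$ norms. Nearly linear work with polylogarithmic depth is known for transshipment \citep{Li20,ASZ20} and for maximum flow \citep{AKL24}. We know of no earlier polylogarithmic competitive ratio for graphs with gains.

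The work closest to ours concerns electrical flows. \citet{SRS18} showed that the entrywise absolute value of the symmetric transfer current matrix has spectral norm $O(\log^2n)$, a property they called localization. \citet{GNS26} improved this to $2\ln n$ by a heat kernel and entropy argument, which we adapt. \citet{GHRSS24} combined localization, multiplicative weights and $\ell_1$ sketches to build a routing from $O(\sqrt m)$ electrical flows, in $\tO(m^{3/2})$ work and $\tO(\sqrt m)$ depth. Our inner loop starts from theirs. Very recently a single electrical routing was shown to be optimal \citep{SE26}. All of these results are for graphs without gains.

\citet{KS71} proved that a $d$-dimensional subspace of any normed space has a projection of norm at most $\sqrt d$. Theorem~\ref{thm:width} replaces dimension by branch-width for subspaces of $\ell_p^m$. Linear programs of small treewidth can be solved in nearly linear time \citep{DLY21}, but that method still takes polynomially many iterations.

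\subsection{Our Techniques}
An oblivious routing is the same thing as a projection onto $\ker B$. We first show that the least squares projections of a two-sparse matrix are localized under every weighting. The proof for graphs follows a random walk and uses conservation of mass, which gains destroy. We are free to change the unit of measurement at each vertex, and we choose these units \emph{as a function of the test vector}, by minimizing a convex function. In the new units the Gram matrix is a signed graph Laplacian plus the diagonal matrix of the walk's own speed measure. The gains then act as killing at rate exactly one, and their total contribution is a constant.

Localization bounds the rows of a least squares projection only on average. A few rows can have norm about $\sqrt m$, which is why multiplicative weights takes $\sqrt m$ rounds in \citet{GHRSS24}. Suppose that we already hold a projection that is within a factor of two of our goal. We can then replace each heavy row by a row of the identity, and apply the old projection to repair the result. The width becomes polylogarithmic. To obtain the old projection we start from inflated capacities, for which plain least squares is good, and halve the inflation $O(\log m)$ times. Chains of successively refined approximations of this kind are familiar from recursive leverage score sampling \citep{KLMMS14}.

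\section{Preliminaries}
For a matrix $N$, $\|N\|_p$ is the operator norm on $\ell_p$. Thus $\|N\|_\infty$ is the largest entry of $|N|\one$. Inequalities between vectors or matrices are entrywise. A \emph{projection onto $V$} is a matrix whose range lies in $V$ and which fixes every vector of $V$.

Let $V\subseteq\RR^m$, $w\in\RR^m_{>0}$ and $W=\diag(w)$. Let $\Pi_w$ be the orthogonal projection onto $W^{1/2}V$, and put $P_w=W^{-1/2}\Pi_wW^{1/2}$. Then $P_wx$ minimizes $\sum_iw_i(x_i-y_i)^2$ over $y\in V$, and we call its computation a \emph{solve}. Since $P_w^\top=WP_wW^{-1}$, a product with $P_w^\top$ is also one solve. So is a solve for $V^\perp$, whose projection with weights $w$ is $I-P_{1/w}^\top$.

\begin{definition}[Localization constant]
$\loc(V)=\sup_{w>0}\big\||\Pi_w|\big\|_2$.
\end{definition}

Rescaling coordinates does not change $\loc(V)$. Also $\loc(V^\perp)\le\loc(V)+1$, and $\loc(V)\le\sqrt m$ by comparison with the Frobenius norm. If $\loc(V)\le\Lambda$, then the row norms $c=|P_w|\one=W^{-1/2}|\Pi_w|\sqrt w$ satisfy
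\begin{equation}\label{eq:avg}
\sum_iw_ic_i^2\le\Lambda^2\sum_iw_i .
\end{equation}

The primitive \textsc{RowNorms}$(N,\theta)$ returns a vector $\hat r$ with $|N|\one\le\hat r\le2|N|\one+\theta\one$, with high probability. It makes $O(\log m)$ parallel products with $N$ (Appendix~\ref{app:tools}). Every call uses fresh randomness, and we condition on the success of all calls.

\section{Algorithm and Analysis}
Localization alone implies that good projections exist.

\begin{lemma}\label{lem:minimax}
For every subspace $V$ and every $p\in[1,\infty]$, there is a projection $P$ onto $V$ with $\||P|\|_p\le\loc(V)$.
\end{lemma}

Appendix~\ref{app:minimax} contains the proof. Algorithm~\ref{alg:outer} constructs such a projection for $p=\infty$, up to a constant factor. Fix $\Lambda\ge\loc(V)$ with $1\le\Lambda\le\sqrt m$, and put
\[
Q=15\Lambda,\qquad F=56Q\Lambda,\qquad\rho=5QF,\qquad T=\lceil\rho\ln m/\Lambda\rceil=O(\Lambda^2\log m).
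\]
The algorithm calls a primitive \textsc{Refine}, given in Section~\ref{sec:refine}. From a projection $P$ with $\|P\|_\infty\le2Q$, it produces a matrix $M$ such that $PM$ is a projection onto the same subspace and $\|PM\|_\infty\le Q$.

\begin{algorithm}[ht]
\caption{\textsc{Recursive Projection}}\label{alg:outer}
{\bf input}: solver for $V\subseteq\RR^m$, bound $\Lambda$\\
{\bf output}: a projection onto $V$, stored as a product
\begin{algorithmic}[1]
\STATE $J\gets\lceil\log_24m\rceil$, \ $P^{(0)}\gets\Pi_{\one}$, \ $\gamma^{(0)}\gets\one$
\FOR{$k=0$ to $J$}
\STATE $\gamma^{(k+1)}\gets\textsc{RowNorms}\big(P^{(0)}\diag(\gamma^{(k)}),1/m\big)/(4\Lambda)$
\ENDFOR
\STATE $\gamma\gets\sum_{k=0}^J\gamma^{(k)}$, and $\Gamma_j\gets\diag\big(\max\{1,\gamma_i/2^j\}\big)_{i\le m}$ for $0\le j\le J$
\FOR{$j=1$ to $J$}
\STATE $M\gets\textsc{Refine}\big(\Gamma_j^{-1}V,\ \Gamma_j^{-1}P^{(j-1)}\Gamma_j\big)$
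\STATE $P^{(j)}\gets P^{(j-1)}\,\Gamma_jM\Gamma_j^{-1}$
\ENDFOR
\STATE {\bf return} $P^{(J)}$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:outer}
With high probability, Algorithm~\ref{alg:outer} returns a projection $P$ onto $V$ with $\|P\|_\infty\le15\Lambda$. It makes $O(\Lambda^4\log^5m)$ solves in $O(\Lambda^2\log^3m)$ rounds. A product with $P$ or $P^\top$ takes $O(\Lambda^2\log^2m)$ solves in $O(\log m)$ rounds. In every solve, the largest and smallest weights have ratio $m^{O(1)}$.
\end{lemma}

We prove this in Appendix~\ref{app:outer}.

\subsection{Refining a Crude Projection}\label{sec:refine}

\begin{algorithm}[ht]
\caption{\textsc{Refine}}\label{alg:refine}
{\bf input}: solver for $V$, projection $P$ onto $V$ with $\|P\|_\infty\le2Q$\\
{\bf output}: a matrix $M$, stored as a list of weights and masks
\begin{algorithmic}[1]
\STATE $q\gets\one/m$
\FOR{$t=1$ to $T$}
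\STATE $\hat\omega\gets\textsc{RowNorms}(P^\top\diag(q),1/m)$
\STATE $w\gets q+\hat\omega/Q+\one/m$
\STATE $\hat c\gets\textsc{RowNorms}(P_w,1)$
\STATE $Z\gets$ the diagonal $0/1$ matrix that selects the indices $j$ with $\hat c_j>F$
\STATE $M_t\gets(I-Z)P_w+Z$
\STATE $\hat\ell\gets\textsc{RowNorms}(PM_t,1)$
\STATE $q_i\gets q_i(1+\hat\ell_i/\rho)$ for all $i$, then normalize $q$ to sum to $1$
\ENDFOR
\STATE {\bf return} $M=\frac1T\sum_{t=1}^TM_t$
\end{algorithmic}
\end{algorithm}

\paragraph{Overview of Algorithm~\ref{alg:refine}:} The distribution $q$ marks the rows that have been heavy so far. Line 7 discards the heavy rows of $P_w$. The resulting matrix still fixes $V$, but its range may leave $V$, so we multiply by $P$. This spreads the error from a discarded row $j$ along column $j$ of $P$. Line 4 anticipates that effect by giving row $j$ extra weight in proportion to the $q$-mass of the column.

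\begin{lemma}\label{lem:refine}
If $\loc(V)\le\Lambda$, then Algorithm~\ref{alg:refine} returns $M$ such that $\|M\|_\infty\le F$, the matrix $PM$ is a projection onto $V$, and $\|PM\|_\infty\le Q$.
\end{lemma}
\begin{proof}
Fix an iteration. Let $\omega=|P|^\top q$, $c=|P_w|\one$ and $\ell=|PM_t|\one$. The entries of $\omega$ sum to at most $2Q$, so those of $\hat\omega$ sum to at most $4Q+1$. Hence
\[
w\ge q,\qquad Qw\ge\omega,\qquad\sum_iw_i\le7,
\]
and \eqref{eq:avg} gives $\sum_iw_ic_i^2\le7\Lambda^2$.

The matrix $M_t=P_w+Z(I-P_w)$ fixes $V$, and each of its rows has $\ell_1$ norm at most $F$. Therefore $PM_t$ is a projection onto $V$ with $\ell\le2QF\one$. In particular $\hat\ell\le(4QF+1)\one\le\rho\one$.

Since $PP_w=P_w$, we have $PM_t=P_w+PZ(I-P_w)$, and so
\[
\ell_i\le c_i+\sum_{j:\,\hat c_j>F}|P_{ij}|(1+c_j).
\]
If $\hat c_j>F$, then $c_j>(F-1)/2\ge F/4\ge1$, which gives $1+c_j\le8c_j^2/F$. Averaging over $q$ and using Cauchy--Schwarz on the first term,
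\[
\sum_iq_i\ell_i\le\Big(\sum_iq_ic_i^2\Big)^{1/2}+\frac8F\sum_j\omega_jc_j^2\le\sqrt7\,\Lambda+\frac{56Q\Lambda^2}{F}\le4\Lambda .
\]
Thus $\sum_iq_i\hat\ell_i\le9\Lambda$ in every iteration.

Now run line 9 without normalization, starting from the all-ones vector. The total weight at the end is at most $m\exp(9\Lambda T/\rho)$. Since $1+x\ge2^x$ on $[0,1]$, the weight of index $i$ is at least $2^{\sum_t\hat\ell^{(t)}_i/\rho}$. Consequently
\[
\frac1T\sum_t\ell^{(t)}_i\le\frac{\rho\ln m/T+9\Lambda}{\ln2}\le\frac{10\Lambda}{\ln2}\le Q
\]
for every $i$. The left side bounds the $\ell_1$ norm of row $i$ of $PM$. Finally, an average of projections onto $V$ is a projection onto $V$.
\end{proof}

A bounded projection can be boosted to a nearly optimal solution, as in \citet{She13,She17} and \citet{KLOS14}. Appendix~\ref{app:boost} proves the version that we need.

\begin{lemma}\label{lem:boost}
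Let $p\in\{1,\infty\}$, and let $P$ be a projection onto $V$ with $\|P\|_p\le\alpha$, where $\alpha\ge2$. Given $x_0$, one can find $e\in x_0+V$ with $\|e\|_p\le(1+\epsilon)\min_{y\in V}\|x_0-y\|_p$ in $O(\alpha^2\epsilon^{-2}\log m)$ rounds. Each round makes $O(\log\alpha)$ products with $P$ or $P^\top$.
\end{lemma}

\subsection{Localization for Two-Sparse Matrices}\label{sec:loc}

\begin{lemma}\label{lem:loc}
If $A\in\RR^{m\times n}$ has at most two nonzeros per row, then $\loc(\range A)\le2\big(1+\sqrt{\ln2n}\big)^2$.
\end{lemma}
\begin{proof}
Weights only rescale the rows of $A$, so it is enough to treat the orthogonal projection $\Pi$ onto $\range A$. We delete zero rows. We may also assume that $A$ contains the rows of $\eta I$ for some $\eta>0$. Indeed, after appending them the new projection has $A(A^\top A+\eta^2I)^{-1}A^\top$ as a principal submatrix, and this tends to $\Pi$ as $\eta\to0$. Since $|\Pi|$ is symmetric and nonnegative, it suffices to bound $z^\top|\Pi|z$ for $z\in\RR^m_{>0}$. Fix $z$ and define
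\[
\mu_u=\sum_{e:\,A_{eu}\ne0}z_e^2>0,\qquad D=\diag(\mu),\qquad\bar\mu=\sum_u\mu_u\le2\|z\|_2^2 .
\]

\paragraph{Scaling.} Up to an overall sign, row $e$ is $\alpha_e\mathbf e_u-\sigma_e\beta_e\mathbf e_v$, where $u=u(e)$, $v=v(e)$, $\alpha_e\ge\beta_e\ge0$ and $\sigma_e=\pm1$. A row with one nonzero has $\beta_e=0$. Let $\bar A$ have rows $\alpha_e\mathbf e_u-\beta_e\mathbf e_v$. It has full column rank, so the function
\[
\phi\mapsto\tfrac12\|\bar A\phi\|_2^2-\sum_u\mu_u\ln\phi_u
\]
attains its minimum on $\RR^n_{>0}$. At the minimizer, $\phi_u(\bar A^\top\bar A\phi)_u=\mu_u$ for all $u$. (This is the classical scaling of a positive definite matrix; see \citealp{KK92}.) Multiply column $u$ of $A$ by $\phi_u$, and relabel the two ends of each row so that $\alpha_e\ge\beta_e$ again. Neither $\Pi$ nor $\mu$ changes, and now $\bar A^\top\bar A\one=\mu$.

Put $c_e=\alpha_e\beta_e$ and
\[
\Delta=\sum_ec_e(\mathbf e_u-\mathbf e_v)(\mathbf e_u-\mathbf e_v)^\top,\qquad
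\Delta_\sigma=\sum_ec_e(\mathbf e_u-\sigma_e\mathbf e_v)(\mathbf e_u-\sigma_e\mathbf e_v)^\top .
\]
The matrices $\bar A^\top\bar A$ and $\Delta+D$ have the same off-diagonal entries and the same row sums, so they are equal. The signs $\sigma_e$ affect only off-diagonal entries. Hence
\begin{equation}\label{eq:scaled}
A^\top A=\Delta_\sigma+D,\qquad\sum_e(\alpha_e-\beta_e)^2=\|\bar A\one\|_2^2=\bar\mu .
\end{equation}

\paragraph{Heat kernel.} The matrix $H_t=\exp(-tD^{-1}\Delta_\sigma)D^{-1}$ is symmetric, and $H_{2t}=H_tDH_t$. With $g^s_t=H_t\mathbf e_s$, the first identity in \eqref{eq:scaled} gives
\[
(A^\top A)^{-1}=\int_0^\infty e^{-t}H_t\,dt=2\sum_s\mu_s\int_0^\infty e^{-2t}g^s_t(g^s_t)^\top dt .
\]
Since $\Pi=A(A^\top A)^{-1}A^\top$, it follows that
\begin{equation}\label{eq:heat}
z^\top|\Pi|z\le2\sum_s\mu_s\int_0^\infty e^{-2t}\big(z^\top|Ag^s_t|\big)^2dt .
\end{equation}

To handle the signs we pass to the usual double cover. Its vertices are $(u,+)$ and $(u,-)$, each of measure $\mu_u$. A row $e$ with $\beta_e>0$ gives two edges $\{(u,\iota),(v,\sigma_e\iota)\}$, for $\iota=\pm$, each of conductance $c_e$. Let $G^s_t$ solve the heat equation
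\[
\mu_x\,\partial_tG(x)=-\sum_{\text{edges }xy}c_{xy}\big(G(x)-G(y)\big),\qquad G^s_0=\mathbf e_{(s,+)}/\mu_s .
\]
Then $G^s_t\ge0$ and $\sum_x\mu_xG^s_t(x)=1$. Subtracting and adding the equations of the two sheets shows that
\[
G^s_t(u,+)-G^s_t(u,-)=g^s_t(u),\qquad G^s_t(u,+)+G^s_t(u,-)=h^s_t(u),
\]
where $h^s_t=\exp(-tD^{-1}\Delta)\mathbf e_s/\mu_s$. In particular $|g^s_t|\le h^s_t$ and $\sum_u\mu_uh^s_t(u)=1$. Because $\Delta\one=0$, we also have
\begin{equation}\label{eq:flat}
\sum_s\mu_sh^s_t=\one .
\end{equation}

Drop the indices $s,t$ and write $(Ag)_e=\pm\big[\beta_e(g(u)-\sigma_eg(v))+(\alpha_e-\beta_e)g(u)\big]$. The quantity $|g(u)-\sigma_eg(v)|$ is at most the sum of $|G(x)-G(y)|$ over the two edges that come from $e$, and $\beta_e\le\sqrt{c_e}$. Therefore $z^\top|Ag|\le X+Y$, where
\[
X=\sum_{\text{edges }xy}z_{xy}\sqrt{c_{xy}}\,|G(x)-G(y)|,\qquad Y=\sum_ez_e(\alpha_e-\beta_e)\,h(u(e)).
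\]
Here $z_{xy}=z_e$ for an edge that comes from row $e$.

\paragraph{The term $X$.} This step is the argument of \citet{GNS26}. For $t>0$, the function $G$ is positive on the component of $(s,+)$ and zero elsewhere. Summing over the edges of that component, let
\[
\mathcal I=\sum_{xy}c_{xy}\big(G(x)-G(y)\big)\big(\ln G(x)-\ln G(y)\big).
\]
The logarithmic mean is at most the arithmetic mean, so $(a-b)^2\le\frac{a+b}2(a-b)(\ln a-\ln b)$ for $a,b>0$. By Cauchy--Schwarz,
\[
X^2\le\mathcal I\cdot\sum_{xy}z_{xy}^2\,\frac{G(x)+G(y)}2\le\frac{\mathcal I}2\sum_x\mu_xG(x)=\frac{\mathcal I}2 .
\]
The entropy $\sum_x\mu_xG(x)\ln G(x)$ has time derivative $-\mathcal I$. It starts at $\ln(1/\mu_s)$, and by Jensen's inequality it never falls below $-\ln(2\bar\mu)$. Thus
\begin{equation}\label{eq:X}
\sum_s\mu_s\int_0^\infty e^{-2t}X^2dt\le\frac12\sum_s\mu_s\ln\frac{2\bar\mu}{\mu_s}\le\frac{\bar\mu}2\ln2n .
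\end{equation}

\paragraph{The term $Y$.} We have $\sum_ez_e^2h(u(e))\le\sum_u\mu_uh(u)=1$. Cauchy--Schwarz therefore gives $Y^2\le\sum_e(\alpha_e-\beta_e)^2h(u(e))$. By \eqref{eq:flat} and the second identity in \eqref{eq:scaled}, $\sum_s\mu_sY^2\le\bar\mu$ at every time. Hence
\begin{equation}\label{eq:Y}
\sum_s\mu_s\int_0^\infty e^{-2t}Y^2dt\le\frac{\bar\mu}2 .
\end{equation}

Minkowski's inequality, applied in \eqref{eq:heat} with \eqref{eq:X} and \eqref{eq:Y}, yields
\[
z^\top|\Pi|z\le\bar\mu\big(1+\sqrt{\ln2n}\big)^2\le2\big(1+\sqrt{\ln2n}\big)^2\|z\|_2^2 .\qedhere
\]
\end{proof}

Theorems~\ref{thm:routing} and~\ref{thm:fast} are derived in Appendices~\ref{app:routing} and~\ref{app:fast}.

\subsection{Generalization to Small Branch-Width}\label{sec:width}
For $S\subseteq[m]$, let $V_S$ consist of the vectors of $V$ that are supported in $S$. The connectivity of $S$ is
\[
\kappa(S)=\dim V-\dim V_S-\dim V_{[m]\setminus S}.
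\]
Equivalently, $\kappa(S)=\dim V|_S-\dim V_S$, where $V|_S$ is the restriction of $V$ to $S$. The subspace $V$ has \emph{branch-width} at most $\tau$ if $[m]$ is the leaf set of a tree of maximum degree three in which every edge splits off a set of connectivity at most $\tau$. This is the branch-width of the associated matroid, up to the convention of adding one.

For example, join two columns of a matrix $A$ when they share a row, and suppose that this graph has treewidth $t$. Hang each row from a bag that contains its support, and duplicate bags to make all degrees at most three. The columns used on both sides of any edge lie in one bag. So $\range A$ has branch-width at most $t+1$.

\begin{lemma}\label{lem:width}
If $V$ has branch-width at most $\tau$, where $1\le\tau\le m$, then $\loc(V)\le\sqrt\tau\,\big(2+\log_{3/2}(m/\tau)\big)$.
\end{lemma}
\begin{proof}
Rescaling coordinates preserves $\kappa$, so it suffices to treat the orthogonal projection $\Pi$ onto $V$. Split $[m]$ recursively. If the current set $S$ has more than $\tau$ elements, some edge of the tree splits off a set $X$ such that $S_1=S\cap X$ and $S_2=S\setminus X$ each have at most $2|S|/3$ elements. The recursion has at most $2+\log_{3/2}(m/\tau)$ levels.

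If $S$ is split, let $U_S$ be the orthogonal complement of $V_{S_1}\oplus V_{S_2}$ in $V_S$. A vector of $V_S$ that lies in $V_X\oplus V_{[m]\setminus X}$ already lies in $V_{S_1}\oplus V_{S_2}$. Hence $\dim U_S\le\kappa(X)\le\tau$. If $S$ is not split, let $U_S=V_S$, which also has dimension at most $\tau$.

The space $V$ is the orthogonal sum of the $U_S$, so $\Pi$ is the sum of their orthogonal projections. Each of these is supported on $S\times S$ and has Frobenius norm at most $\sqrt\tau$. The sets on one level are disjoint, so each level contributes at most $\sqrt\tau$ to $\||\Pi|\|_2$.
\end{proof}

Theorem~\ref{thm:width} is proved in Appendix~\ref{app:width}.

\begin{thebibliography}{99}\small
\bibitem[Agarwal et~al.(2024)]{AKL24} Agarwal, A., Khanna, S., Li, H., Patil, P., Wang, C., White, N., and Zhong, P. Parallel approximate maximum flows in near-linear work and polylogarithmic depth. \emph{SODA}, 2024.
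\bibitem[Ahmadinejad et~al.(2019)]{AJSS19} Ahmadinejad, A., Jambulapati, A., Saberi, A., and Sidford, A. Perron--Frobenius theory in nearly linear time. \emph{SODA}, 2019.
\bibitem[Andoni et~al.(2020)]{ASZ20} Andoni, A., Stein, C., and Zhong, P. Parallel approximate undirected shortest paths via low hop emulators. \emph{STOC}, 2020.
\bibitem[arXiv:2612.06765(2026)]{TS26} Two-sparse finite-sum optimization. arXiv:2612.06765, 2026.
\bibitem[arXiv:2612.36280(2026)]{SE26} Single electrical routing is an optimal oblivious routing. arXiv:2612.36280, 2026.
\bibitem[Bartal \& Leonardi(1999)]{BL99} Bartal, Y. and Leonardi, S. On-line routing in all-optical networks. \emph{Theoretical Computer Science}, 221, 1999.
\bibitem[Daitch \& Spielman(2008)]{DS08} Daitch, S.~I. and Spielman, D.~A. Faster approximate lossy generalized flow via interior point algorithms. \emph{STOC}, 2008.
\bibitem[Dong et~al.(2021)]{DLY21} Dong, S., Lee, Y.~T., and Ye, G. A nearly-linear time algorithm for linear programs with small treewidth. \emph{STOC}, 2021.
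\bibitem[Englert \& R\"acke(2009)]{ER09} Englert, M. and R\"acke, H. Oblivious routing for the $L_p$-norm. \emph{FOCS}, 2009.
\bibitem[Freund \& Schapire(1999)]{FS99} Freund, Y. and Schapire, R.~E. Adaptive game playing using multiplicative weights. \emph{Games and Economic Behavior}, 29, 1999.
\bibitem[Goranci et~al.(2024)]{GHRSS24} Goranci, G., Henzinger, M., R\"acke, H., Sachdeva, S., and Sricharan, A.~R. Electrical flows for polylogarithmic competitive oblivious routing. \emph{ITCS}, 2024.
\bibitem[Gurel-Gurevich et~al.(2026)]{GNS26} Gurel-Gurevich, O., Nachmias, A., and Sachdeva, S. A tight bound on localization of electrical flows. arXiv:2605.24130, 2026.
\bibitem[Indyk(2006)]{Ind06} Indyk, P. Stable distributions, pseudorandom generators, embeddings, and data stream computation. \emph{Journal of the ACM}, 53, 2006.
\bibitem[Jambulapati et~al.(2022)]{JLS22} Jambulapati, A., Liu, Y.~P., and Sidford, A. Improved iteration complexities for overconstrained $p$-norm regression. \emph{STOC}, 2022.
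\bibitem[Jiang et~al.(2025)]{JKLS25} Jiang, S., Kapralov, M., Li, L., and Sidford, A. Generalized flow in nearly-linear time on moderately dense graphs. arXiv:2510.17740, 2025.
\bibitem[Kadec \& Snobar(1971)]{KS71} Kadec, M.~I. and Snobar, M.~G. Some functionals over a compact Minkowski space. \emph{Mathematical Notes}, 10, 1971.
\bibitem[Kapralov et~al.(2014)]{KLMMS14} Kapralov, M., Lee, Y.~T., Musco, C., Musco, C., and Sidford, A. Single pass spectral sparsification in dynamic streams. \emph{FOCS}, 2014.
\bibitem[Kelner et~al.(2014)]{KLOS14} Kelner, J.~A., Lee, Y.~T., Orecchia, L., and Sidford, A. An almost-linear-time algorithm for approximate max flow in undirected graphs, and its multicommodity generalizations. \emph{SODA}, 2014.
\bibitem[Khachiyan \& Kalantari(1992)]{KK92} Khachiyan, L. and Kalantari, B. Diagonal matrix scaling and linear programming. \emph{SIAM Journal on Optimization}, 2, 1992.
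\bibitem[Li(2020)]{Li20} Li, J. Faster parallel algorithm for approximate shortest path. \emph{STOC}, 2020.
\bibitem[Liu et~al.(2026)]{LST26} Liu, C.-H., Sidford, A., and Tu, T.-W. Near-optimal parallel $M$-matrix scaling. arXiv:2610.22302, 2026.
\bibitem[Maggs et~al.(1997)]{MMVW97} Maggs, B.~M., Meyer auf der Heide, F., V\"ocking, B., and Westermann, M. Exploiting locality for data management in systems of limited bandwidth. \emph{FOCS}, 1997.
\bibitem[Peng(2016)]{Pen16} Peng, R. Approximate undirected maximum flows in $O(m\,\mathrm{polylog}(n))$ time. \emph{SODA}, 2016.
\bibitem[Peng \& Spielman(2014)]{PS14} Peng, R. and Spielman, D.~A. An efficient parallel solver for SDD linear systems. \emph{STOC}, 2014.
\bibitem[R\"acke(2008)]{Rae08} R\"acke, H. Optimal hierarchical decompositions for congestion minimization in networks. \emph{STOC}, 2008.
\bibitem[Schild et~al.(2018)]{SRS18} Schild, A., Rao, S., and Srivastava, N. Localization of electrical flows. \emph{SODA}, 2018.
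\bibitem[Sherman(2013)]{She13} Sherman, J. Nearly maximum flows in nearly linear time. \emph{FOCS}, 2013.
\bibitem[Sherman(2017)]{She17} Sherman, J. Generalized preconditioning and undirected minimum-cost flow. \emph{SODA}, 2017.
\end{thebibliography}

\appendix

\section{Standard Tools}\label{app:tools}
\paragraph{Row norms.} We use the estimator of \citet{Ind06}. Let $r=|N|\one$, and let $\xi$ have independent standard Cauchy entries. Then $(N\xi)_i$ is $r_i$ times a standard Cauchy variable. With high probability, the median of $|(N\xi)_i|$ over $O(\log m)$ repetitions lies in $[\frac34r_i,\frac54r_i]$ for every $i$. \textsc{RowNorms} adds $\theta/10$ to the median and multiplies by $4/3$. Its guarantee holds even if each entry of each product has additive error $\theta/10$.

\paragraph{Linear systems.} \citet{PS14} solve a symmetric diagonally dominant (SDD) system with $m$ nonzeros and condition number $K$ to relative error $\eta$, with high probability, in $m\,\mathrm{polylog}(mK/\eta)$ work and $\mathrm{polylog}(mK/\eta)$ depth. The following consequence is known \citep{DS08,AJSS19,LST26}. We recall the reduction of \citet{AJSS19} to make the depth explicit.

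\begin{lemma}\label{lem:solver}
Let $A\in[-1,1]^{m\times n}$ have at most two nonzeros per row, with $n=O(m)$, and let $\lambda,\eta\in(0,1)$. A system in $A^\top A+\lambda I$ can be solved to relative error $\eta$, with high probability, in $m\,\mathrm{polylog}(m/(\lambda\eta))$ work and $\mathrm{polylog}(m/(\lambda\eta))$ depth.
\end{lemma}
\begin{proof}
Let $C=\bar A^\top\bar A$, with $\bar A$ as in Section~\ref{sec:loc}. For $\nu>0$, the matrix $C+\nu I$ is positive definite with nonpositive off-diagonal entries, so its inverse is nonnegative. Call $v$ a \emph{certificate} for $\nu$ if $(C+\nu I)v\in[\frac12,\frac32]^n$. A certificate satisfies $1/(2(m+\nu))\le v_u\le2\sqrt n/\nu$. Multiplying $C+\nu I$ on both sides by $\diag(v)$ makes it SDD. The same holds for $A^\top A+\nu I$, which has the same diagonal and off-diagonal entries that are no larger in absolute value.

For $\nu\ge4m$, the vector $\one/\nu$ is a certificate. Given a certificate for $\nu$, we can solve systems in $C+\nu I$. This matrix is within a factor of two of $C+\frac\nu2I$ in the spectral order, so logarithmically many preconditioned iterations produce a certificate for $\nu/2$. Start at $\nu=2^k\lambda\ge4m$, with $k$ minimal, and halve $k$ times.
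\end{proof}

\section{Proof of Lemma~\ref{lem:minimax}}\label{app:minimax}
Let $p'$ be conjugate to $p$. Let $\mathcal D$ be the set of matrices $N$ with $0\le N\le gf^\top$ for some $f,g\ge0$ such that $\|f\|_p\le1$ and $\|g\|_{p'}\le1$. This set is compact. It is also convex. Indeed, by H\"older's inequality, $\theta g_1f_1^\top+(1-\theta)g_2f_2^\top\le gf^\top$ for the coordinatewise means
\[
f=\big(\theta f_1^p+(1-\theta)f_2^p\big)^{1/p},\qquad g=\big(\theta g_1^{p'}+(1-\theta)g_2^{p'}\big)^{1/p'},
\]
where an infinite exponent means the maximum.

We have $\||P|\|_p=\max_{N\in\mathcal D}\langle N,|P|\rangle$. The pairing is linear in $N$ and convex in $P$, and the projections onto $V$ form an affine space. By Sion's minimax theorem, it suffices to show that $\inf_P\langle N,|P|\rangle\le\loc(V)$ for each $N\in\mathcal D$.

Suppose that $N\le gf^\top$, and increase $f$ and $g$ slightly to make them positive. For $w_i=g_i/f_i$,
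\[
g^\top|P_w|f=\sum_{i,j}\sqrt{f_ig_i}\;|\Pi_w|_{ij}\sqrt{f_jg_j}\le\loc(V)\,\langle f,g\rangle .
\]
As the increase tends to zero, the limit of $\langle f,g\rangle$ is at most $1$. The infimum of $\||P|\|_p$ is attained because its sublevel sets are compact. \qed

\section{Proof of Lemma~\ref{lem:outer}}\label{app:outer}
Write $\Pi=\Pi_{\one}$. The guarantee of \textsc{RowNorms} gives
\[
|\Pi|\gamma^{(k)}\le4\Lambda\gamma^{(k+1)},\qquad\|\gamma^{(k+1)}\|_2\le\tfrac12\|\gamma^{(k)}\|_2+\tfrac14 .
\]
Hence $\|\gamma^{(k)}\|_2\le2^{-k}\sqrt m+\frac12$. It follows that $\gamma^{(J+1)}\le\one=\gamma^{(0)}$ and that $\one\le\gamma\le4m\one$. Therefore
\[
|\Pi|\gamma\le4\Lambda\sum_{k=1}^{J+1}\gamma^{(k)}\le4\Lambda\gamma .
\]

We show by induction that $P^{(j)}$ is a projection onto $V$ with $\|\Gamma_j^{-1}P^{(j)}\Gamma_j\|_\infty\le Q$. The last display is the case $j=0$. Since $\Gamma_j\le\Gamma_{j-1}\le2\Gamma_j$, the hypothesis for $j-1$ gives $\|\Gamma_j^{-1}P^{(j-1)}\Gamma_j\|_\infty\le2Q$. This matrix is a projection onto $\Gamma_j^{-1}V$, which has the same localization constant as $V$. Lemma~\ref{lem:refine} completes the step. As $\Gamma_J=I$, we get $\|P^{(J)}\|_\infty\le Q$.

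A solve for $\Gamma_j^{-1}V$ with weights $w$ is a solve for $V$ with weights $\Gamma_j^{-2}w$. The entries of $w$ lie in $[1/m,7]$, so the weights have polynomially bounded ratio.

The matrix $P^{(j)}$ is a product of $\Pi$ and $j$ further factors. Each factor is an average of $T$ terms that can be applied in parallel. A product with $P^{(j)}$ or its transpose therefore takes at most $1+JT$ solves, in at most $1+J$ rounds. There are $JT$ iterations of \textsc{Refine} in total, and each needs $O(\log m)$ such products in a constant number of batches. The stated counts follow. \qed

\paragraph{Inexact solves.} The matrices $P^{(j)}$ are defined exactly by the weights and masks that the algorithm chooses. They influence these choices only through \textsc{RowNorms}, which tolerates additive errors. There are $O(\log m)$ factors, each of norm $m^{O(1)}$, and with high probability all Cauchy entries are $m^{O(1)}$. Suppose that each solve on an input $x$ has error at most $\eta\|x\|_2$. Then a product of $P^{(j)}$ or its transpose with $x$ has error at most $\eta\,m^{O(\log m)}\|x\|_2$. So it suffices to take $\log(1/\eta)=O(\log^2m+\log(1/\zeta))$ for the lemma to hold, with final products accurate to $\zeta\|x\|_2$.

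\section{Proof of Lemma~\ref{lem:boost}}\label{app:boost}
Let $e^*\in x_0+V$ have minimum norm $d$, and put $r=(I-P)x_0=(I-P)e^*$. Then $d\le\|r\|_p\le(1+\alpha)d$. If $r=0$ we return it. Otherwise we try in parallel the $O(\log\alpha)$ powers of two between $\|r\|_p/(1+\alpha)$ and $2\|r\|_p$, and return the best result. One of them, $\Theta$, satisfies $d\le\Theta\le2d$. Consider the game
\[
\min_{\|x\|_p\le\Theta}\ \max_{\|y\|_{p'}\le1}\ \langle y,\,r+Px\rangle .
\]
Its value is $d$, because $r+Px\in x_0+V$ for every $x$, while $r+Pe^*=e^*$. Its payoffs are at most $3\alpha\Theta$ in absolute value.

One strategy set is an $\ell_1$ ball, which has $2m$ vertices. The other is a cube, on which a best response is given by a sign vector. Let the first player use multiplicative weights and let the second play best responses. Each round needs one product with $P$ and one with $P^\top$. After $O(\alpha^2\epsilon^{-2}\log m)$ rounds, both average strategies are optimal to within $\epsilon\Theta/2$ \citep{FS99}. So the average $\bar x$ gives $e=r+P\bar x$ with $\|e\|_p\le(1+\epsilon)d$. \qed

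\paragraph{Inexact products.} Suppose that products have error at most $\zeta$ times the norm of the input, and put $\zeta'=\mathrm{poly}(m\alpha)\,\zeta\|x_0\|_p$. If the computed $r$ has norm at most $\zeta'$, we return it. Otherwise its norm is correct within a factor of two, which widens the range of guesses by a constant, and every payoff is correct to within $\zeta'$. In both cases the output lies within $O(\zeta')$ of $x_0+V$ and has norm at most $(1+\epsilon)d+O(\zeta')$.

\section{Proof of Theorem~\ref{thm:routing}}\label{app:routing}
\paragraph{Upper bound.} By Lemmas~\ref{lem:minimax} and~\ref{lem:loc}, there is a projection $P$ onto $\range(B^\top)$ with $\||P|\|_{p'}\le2(1+\sqrt{\ln2n})^2$. The matrix $E=P^\top$ is idempotent with kernel $\ker B$, so $BE=B$. Put $R=EB^+$. Then $RB=E$ and $BRB=B$, and $\||E|\|_p=\||P|\|_{p'}$.

\paragraph{Lower bound.} We use the standard trace argument. Suppose that a matrix $S$ maps $V\subseteq\RR^m$ into itself, and that $P$ is a projection onto $V$. For $p\in\{1,\infty\}$,
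\begin{equation}\label{eq:trace}
\tr(S|_V)=\tr(SP)\le\max_{i,j}|S_{ij}|\sum_{i,j}|P_{ij}|\le m\max_{i,j}|S_{ij}|\cdot\|P\|_p .
\end{equation}

Let $k$ be a power of two, and let $U$ be the $k\times k$ Sylvester--Hadamard matrix, normalized so that $U^2=I$. The matrix $S=\left(\begin{smallmatrix}0&U\\U&0\end{smallmatrix}\right)$ fixes every vector of $V_0=\{(x,Ux):x\in\RR^k\}$. By \eqref{eq:trace}, every projection onto $V_0$ has norm at least $\sqrt k/2$.

The fast Hadamard transform computes $Ux$ with $k\log_2k$ gates of the form $c=(a\pm b)/\sqrt2$. Define a matrix $A_L$ with one column for each input and each gate, so that $n=k+k\log_2k$. It has one row that reads each input, one row that reads each output, and one row $L\cdot(c-(a\pm b)/\sqrt2)$ for each gate. Every row has at most three nonzeros. For a fixed matrix $C$,
\[
\range A_L=\{(x,\ Ux+Cs/L,\ s):x\in\RR^k,\ s\in\RR^{k\log_2k}\}.
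\]

Suppose that, for arbitrarily large $L$, there were projections onto $\range A_L$ of norm at most $\sqrt k/4$ in $\ell_1$ or in $\ell_\infty$. A subsequence would converge to a projection onto $V_0\oplus\RR^{k\log_2k}$ with the same bound. Its leading $2k\times2k$ block would be a projection onto $V_0$ of norm at most $\sqrt k/4$, a contradiction.

Now take $B=A_L^\top$ with $L$ large. For every linear oblivious routing $R$, the matrix $(RB)^\top$ is a projection onto $\range A_L$. Hence $\|RB\|_p>\sqrt k/4=\Omega(\sqrt{n/\log n})$ for $p\in\{1,\infty\}$. \qed

\section{Proof of Theorem~\ref{thm:fast}}\label{app:fast}
Let $\eta=\delta/4$ and $B'=[\,B\ \ \eta I\,]$. This matrix is two-sparse and has $O(m)$ columns. Let $V$ be $\ker B'$ or $\range(B'^\top)$. By Lemma~\ref{lem:loc}, both $V$ and $V^\perp$ have localization constant $O(\log n)$.

A solve for either space reduces to a linear system in $B'WB'^\top$. We normalize the largest weight to $1$, so the smallest is $m^{-O(1)}$. The system then has the form of Lemma~\ref{lem:solver} with $\lambda=\delta^2m^{-O(1)}$. So a solve to error $2^{-\mathrm{polylog}(m/(\epsilon\delta))}$ takes $\tO(m)$ work and $\tO(1)$ depth.

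For $p=\infty$, run Algorithm~\ref{alg:outer} on $V$. For $p=1$, run it on $V^\perp$ to obtain $P'$, and use $I-P'^\top$. In either case we have a projection onto $V$ of $\ell_p$ norm $O(\log n)$, which is built and applied with polylogarithmically many solves. We now use Lemma~\ref{lem:boost} with accuracy $\epsilon/2$. For any $x_0$ and any $\zeta=(\epsilon\delta/m)^{O(1)}$, it gives a vector $e$ within $\zeta\|x_0\|_p$ of $x_0+V$ such that
\[
\|e\|_p\le(1+\epsilon/2)\min_{y\in V}\|x_0-y\|_p+\zeta\|x_0\|_p .
\]
The total cost is $\tO(m/\epsilon^2)$ work and $\tO(1/\epsilon^2)$ depth.

For (a), take $V=\ker B'$ and $x_0=(0,b/\eta)$. The minimum is at most $\opt_p(b)$, and $\|x_0\|_p\le m\opt_p(b)/\eta$. Write $e=(f,s)$. For small enough $\zeta$ we have $\|e\|_p\le(1+\epsilon)\opt_p(b)$ and $\|Bf+\eta s-b\|_p\le\frac\delta2\opt_p(b)$. Since $\eta\|s\|_p\le\frac\delta2\opt_p(b)$, the flow $f$ satisfies both requirements.

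For (b), take $V=\range(B'^\top)$ and $x_0=(y,0)$. For every $x^*$, the minimum is at most $\|B^\top x^*-y\|_p+\eta\|x^*\|_p$. The output $e=(e_1,e_2)$ is within $\zeta\|y\|_p$ of $(y-B^\top x',-\eta x')$ for some $x'$. Return $x=-e_2/\eta$. Then
\[
\|B^\top x-y\|_p\le\|e\|_p+(1+m/\eta)\,\zeta\|y\|_p ,
\]
which gives the claim for small enough $\zeta$. \qed

\section{Proof of Theorem~\ref{thm:width}}\label{app:width}
The upper bound follows from Lemmas~\ref{lem:minimax} and~\ref{lem:width}. For (b), apply Lemmas~\ref{lem:outer} and~\ref{lem:boost} with $\Lambda=O(\sqrt\tau\log m)$, passing to $V^\perp$ when $p=1$ as in Appendix~\ref{app:fast}. The algorithm needs only $\tau$, and not the tree.

For (a), write $m=2^h\tau$ and index the coordinates by $[2^h]\times[\tau]$. For a dyadic interval $I\subseteq[2^h]$ at depth $j(I)\in\{0,\dots,h-1\}$, let $\psi_I$ be $+1$ on the left half of $I$, $-1$ on its right half, and $0$ elsewhere. Let $U$ be the normalized $\tau\times\tau$ Sylvester--Hadamard matrix. It has trace zero, so its eigenspace $E_j$ for the eigenvalue $(-1)^j$ has dimension $\tau/2$. Define
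\[
V=\bigoplus_I\psi_I\otimes E_{j(I)},\qquad S=\Big(\sum_I(-1)^{j(I)}\psi_I\psi_I^\top\Big)\otimes U .
\]

To bound the branch-width, use the dyadic tree, with an arbitrary binary tree below each block $\{x\}\times[\tau]$. Let $X=I\times[\tau]$, where $I$ is a dyadic interval or a single point. The space $V|_X$ lies in the span of $V_X$ and $\one_I\otimes\RR^\tau$, so $\kappa(X)\le\tau$. A set inside one block has at most $\tau$ elements, and hence connectivity at most $\tau$. So $V$ has branch-width at most $\tau$.

The matrix $S$ multiplies $\psi_I\otimes E_{j(I)}$ by the length of $I$. The lengths on each of the $h$ levels sum to $2^h$, so $\tr(S|_V)=hm/2$. Each entry of the first tensor factor of $S$ is an alternating sum $1-1+1-\cdots$, plus at most one further term $\pm1$. Thus $|S_{ij}|\le2/\sqrt\tau$. By \eqref{eq:trace}, every projection onto $V$ has $\ell_1$ and $\ell_\infty$ norm at least
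\[
\frac{h\sqrt\tau}4=\frac{\sqrt\tau}4\log_2\frac m\tau .
\]
This proves (a). \qed

\end{document}
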